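\documentclass[a4paper]{amsart}

\usepackage[dvipsnames]{xcolor}
\usepackage{hyperref}
\hypersetup{colorlinks=true,linkcolor=Maroon,citecolor=OliveGreen,urlcolor=Maroon}
\usepackage{amssymb,mathtools}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\C}{\mathbf{C}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\Qbar}{\overline{\mathbf{Q}}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Orb}{\mathcal{O}}
\newcommand{\amin}{a_{\min}}
\newcommand{\amax}{a_{\max}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Ad}{Ad}
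\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\real}{Re}

\begin{document}
\baselineskip=13pt

\title{Dimension expansion in Zariski dense groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study how subspaces of an irreducible representation of a complex simple algebraic group grow under a fixed finite set $S$ of group elements. We prove that if $S$ generates a Zariski dense subgroup, then every subspace of at most half the dimension grows by a factor $1+\epsilon$. Here $\epsilon>0$ depends only on $S$ and on the ratio between the largest and the smallest nonzero coordinate of the highest weight. In particular, it is uniform over all irreducible representations of $\SL_2(\C)$, over all symmetric powers of $\C^m$, and along every ray of highest weights. When the subgroup is not discrete, we show that $\epsilon$ is uniform over all irreducible representations. No compactness or arithmetic hypothesis is needed. The main new tool is an isoperimetric inequality for projections in an irreducible representation.
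\end{abstract}

\maketitle

\section{Introduction}

\subsection{Growth of subspaces}

Let a group $G$ act irreducibly on a finite-dimensional complex vector space $V$, and let $U\le V$ be a nonzero subspace. Jezernik and \v{S}penko \cite{JS25} asked how quickly the translates of $U$ fill $V$, and called the least $d$ with $g_1U+\dots+g_dU=V$ the \emph{additive diameter}. They computed it for the irreducible representations of $\SL_2(\C)$ and bounded it for the conjugation representation of $\SL_m(\C)$. Later they determined it up to a logarithmic factor for all reductive groups \cite{JS26}. Their model is the product theorem for finite simple groups: small objects should grow by a definite factor, and large ones should quickly cover everything.

In these results the translates are chosen after $U$ is known. In the theory of growth in groups, the generators are given in advance. We take up this harder version of the problem. For a finite set $S\subseteq G$, put
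\[
  \partial_S U=\dim\Big(U+\sum_{s\in S}sU\Big)-\dim U .
\]
We say that $V$ is an \emph{$\epsilon$-dimension expander} with respect to $S$ if $\partial_SU\ge\epsilon\dim U$ for every subspace $U$ with $\dim U\le\frac12\dim V$. Which sets $S$ have this property, with $\epsilon$ independent of $V$?

\subsection{Expansion in groups}

For the corresponding question about graphs, the answer is Zariski density. If $S\subseteq\SL_m(\ZZ)$ generates a Zariski dense subgroup, then its reductions modulo large primes give expander Cayley graphs; see \cite{SGV12} and the references there. In a compact simple Lie group, a finite set that generates a dense subgroup has a spectral gap provided its entries are algebraic. This is due to Bourgain and Gamburd \cite{BG08} and Benoist and de Saxc\'e \cite{BdS16}. It is conjectured that algebraicity is unnecessary. Boutonnet, Ioana and Salehi Golsefidy \cite{BIS17} proved a local version for dense subgroups of noncompact groups.

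\subsection{Dimension expanders}

Lubotzky and Zelmanov \cite{LZ08} showed that a spectral gap makes irreducible \emph{unitary} representations into dimension expanders. Together with \cite{BdS16}, this answers our question when $S$ has algebraic entries and generates a dense subgroup of a compact form of $G$. Their argument needs the group to preserve a Hermitian inner product, so it says nothing about $\SL_2(\ZZ)$ acting on binary forms.

Other dimension expanders have been built from monotone maps \cite{BY13} and from error-correcting codes \cite{FG15,GRX21}. The optimal expansion of generic and of random matrices was found in \cite{Rei24,JR26}. In all these works the matrices are either designed for the purpose or chosen at random. We know of no earlier result for an arbitrary given set of generators.

\subsection{Contributions -- Expansion from Zariski density}

Throughout, $G$ is a connected complex algebraic group with simple Lie algebra $\g$, and $V(\lambda)$ is its irreducible representation of highest weight $\lambda\ne0$. Write $\lambda=\sum_i a_i\omega_i$ in terms of the fundamental weights. Let $\amax$ and $\amin$ be the largest and the smallest of the \emph{nonzero} coordinates $a_i$. We call
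\[
  \kappa(\lambda)=\amax/\amin
\]
the \emph{eccentricity} of $\lambda$.

\subsubsection{Arbitrary Zariski dense subgroups}

\begin{theorem}\label{thm:main}
Let $S\subseteq G$ be a finite set that generates a Zariski dense subgroup. There is $c>0$, depending only on $G$ and $S$, such that
\[
  \dim\Big(U+\sum_{s\in S}sU\Big)\ge\Big(1+\frac{c}{\kappa(\lambda)^2}\Big)\dim U
\]
for every $\lambda$ and every subspace $U\le V(\lambda)$ with $\dim U\le\frac12\dim V(\lambda)$.
\end{theorem}

The eccentricity is constant along each ray $k\lambda$. It equals $1$ for every irreducible representation of $\SL_2(\C)$ and for every $\Sym^k\C^m$. For $\SL_2(\C)$ we thus get a complete answer: the irreducible representations are uniform dimension expanders with respect to $S$ if and only if $\langle S\rangle$ is Zariski dense. Corollary \ref{cor:converse} gives such a characterization for every $G$.

\begin{example}
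On the space $\C[x]_{\le k}$, consider the maps
\[
  (Af)(x)=f(x+1),\qquad (Bf)(x)=x^kf(1/x).
\]
These are Pascal's matrix and the reversal of coordinates. Up to scalars, they come from two generators of a Zariski dense subgroup of $\SL_2(\C)$. Hence there is an absolute constant $\epsilon>0$ such that $\dim(U+AU+BU)\ge(1+\epsilon)\dim U$ for all $k$ and all $U$ of dimension at most $(k+1)/2$.

There is no analogue for the Lie algebra. The upper closed subspaces of \cite{JS25} gain only one dimension when all of $\mathfrak{sl}_2(\C)$ is applied to them.
\end{example}

\subsubsection{Nondiscrete subgroups}

When the subgroup is not discrete in the usual topology, the dependence on the weight disappears altogether.

\begin{theorem}\label{thm:nondiscrete}
Let $S\subseteq G$ be a finite set that generates a Zariski dense subgroup which is not discrete. There is $\epsilon>0$ such that every irreducible representation of $G$ is an $\epsilon$-dimension expander with respect to $S$.
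\end{theorem}

This applies, for example, to $\SL_m(\ZZ[1/2])$, to $\SL_m(\ZZ[\sqrt2])$, and to every finitely generated dense subgroup of a real form of $G$, whether or not its entries are algebraic. For discrete subgroups of groups of rank at least two, we have not been able to remove the eccentricity from Theorem \ref{thm:main}; see Question \ref{q:ecc}.

\subsubsection{An isoperimetric inequality}

The discrete case of Theorem \ref{thm:main} does not use a spectral gap theorem. It rests on an inequality in which $S$ plays no role. Let $K\le G$ be a maximal compact subgroup with Lie algebra $\mathfrak k$, and let $X_1,\dots,X_D$ be an orthonormal basis of $\sqrt{-1}\,\mathfrak k$ for the Killing form. Equip $V(\lambda)$ with a $K$-invariant inner product, and let $P_U$ be the orthogonal projection onto $U$. Define the \emph{energy} of $U$ using the Hilbert--Schmidt norm:
\[
  \En(U)=\sum_{i=1}^D\big\|[X_i,P_U]\big\|_2^2 .
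\]

\begin{theorem}\label{thm:iso}
There is $c>0$, depending only on $G$, such that every subspace $U\le V(\lambda)$ with $\dim U\le\frac12\dim V(\lambda)$ satisfies
\[
  \En(U)\ge c\,\frac{\amin^2}{\amax}\,\dim U .
\]
\end{theorem}

For $V(k\lambda)$ the bound is of order $k\dim U$, which is sharp (Example \ref{ex:borel}). The least nonzero eigenvalue of the Casimir operator on $\End V$ gives only a bound of order $\dim U$. The extra factor $k$ is exactly what uniform expansion requires. For lines, the inequality follows from the classical fact that highest weight vectors have minimal uncertainty \cite{DF77}.

\subsection{Applications -- Covering by short words}

Our theorems control both stages of the covering problem in \cite{JS25} with translates that do not depend on $U$. Take a subspace of relative dimension $\alpha$ in a representation of bounded eccentricity. Its translates by the words in $S$ of length $O(\log(1/\alpha\beta))$ span all but a proportion $\beta$ of the space, however large the representation is (Corollary \ref{cor:cover}).

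\subsection{Reader's Guide}

Section \ref{sec:defect} fixes notation and explains the strategy. Section \ref{sec:iso} proves the isoperimetric inequality. Section \ref{sec:unbounded} shows that a subspace which is almost invariant under an unbounded Zariski dense subgroup has a translate of small energy, and this settles the discrete case. Section \ref{sec:nondiscrete} treats nondiscrete subgroups by a different method, which combines the local spectral gap of \cite{BIS17} with an inner product adapted to the subspace. Section \ref{sec:applications} contains the corollaries and some questions.

\section{Defect and Energy}\label{sec:defect}

\subsection{Notation}

Write $(\cdot,\cdot)$ for the Killing form. It is positive definite on $\p=\sqrt{-1}\,\mathfrak k$. Choose a maximal abelian subspace $\mathfrak a\le\p$ and a system of positive roots, and regard weights as elements of $\mathfrak a$. Let $\varrho$ be half the sum of the positive roots.

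We put
\[
  V=V(\lambda),\qquad n=\dim V,\qquad u=\dim U,\qquad \delta=u/n,
\]
and we always assume $U\neq0$. We do not distinguish elements of $G$ and $\g$ from the operators they induce on $V$. Elements of $\p$ act by self-adjoint operators. The trace norm, the Hilbert--Schmidt norm and the operator norm are denoted by $\|\cdot\|_1$, $\|\cdot\|_2$ and $\|\cdot\|_\infty$.

The letters $c$ and $C$ denote positive constants that may change from line to line. They never depend on $\lambda$ or $U$. Every element of $\p$ is $K$-conjugate into $\mathfrak a$, and every weight of $V$ has length at most $|\lambda|$. Therefore, for any fixed norm on $\g$,
\begin{equation}\label{eq:opnorm}
  \|Y\|_\infty\le C\amax|Y|\qquad(Y\in\g).
\end{equation}
Integrals over compact groups and their orbits are taken with respect to the invariant probability measure. By Schur's lemma,
\begin{equation}\label{eq:schur}
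  n\int_K kAk^{-1}\,dk=\tr(A)\,I\qquad(A\in\End V).
\end{equation}

\subsection{Strategy for proving expansion}

The \emph{defect} of $U$ at $g\in G$ is
\[
  \ell_U(g)=\dim(U+gU)-\dim U .
\]
We have $\ell_U(g^{-1})=\ell_U(g)$. Counting dimensions in $U+gU+ghU$ gives $\ell_U(gh)\le\ell_U(g)+\ell_U(h)$. So if $\gamma$ has word length $|\gamma|$ with respect to $S\cup S^{-1}$, then
\begin{equation}\label{eq:word}
  \ell_U(\gamma)\le|\gamma|\,\partial_SU .
\end{equation}
It is thus enough to bound $u$ by a multiple of the defects at finitely many fixed elements of $\langle S\rangle$.

Projections see the defect, and they do so in every position of the subspace.

\begin{lemma}\label{lem:proj}
Let $g\in G$ and $b\in\GL(V)$, and put $R=P_{bgU}-P_{bU}$. Then $\|R\|_1\le2\ell_U(g)$ and $\|R\|_2^2\le2\ell_U(g)$.
\end{lemma}

\begin{proof}
The operator $R$ vanishes on $bU\cap bgU$ and on $(bU+bgU)^\perp$, so its rank is at most $2\ell_U(g)$. As a difference of two orthogonal projections, it has norm at most $1$.
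\end{proof}

Lubotzky and Zelmanov use such an estimate with $b=I$. We shall exploit the freedom in $b$. In Section \ref{sec:unbounded} it ranges over a compact subset of $G$, and in Section \ref{sec:nondiscrete} it is chosen to suit $U$.

\subsection{Examples}

Let $\omega\in\Lambda^uV$ be a unit vector representing $U$, and write $P=P_U$. Expanding in an orthonormal basis adapted to $U$, we get, for $Y\in\g$,
\begin{equation}\label{eq:variance}
  \langle Y\omega,\omega\rangle=\tr(PY),\qquad
  \|Y\omega\|^2-|\langle Y\omega,\omega\rangle|^2=\|(I-P)YP\|_2^2 .
\end{equation}
Also $\En(U)=2\sum_i\|(I-P)X_iP\|_2^2$, since each $X_i$ is self-adjoint.

\begin{example}\label{ex:borel}
Suppose that $U$ is stable under the Borel subgroup, and let $\mu$ be the sum of its weights. Then $\omega$ is a highest weight vector of weight $\mu$, so the Casimir operator $\sum_iX_i^2$ acts on it by $(\mu,\mu+2\varrho)$. By \eqref{eq:variance},
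\[
  \En(U)=4(\mu,\varrho)\le C\amax u .
\]
Such subspaces exist in every dimension. Hence Theorem \ref{thm:iso} is sharp up to a constant for all $u\le n/2$ when the eccentricity is bounded.
\end{example}

\begin{example}\label{ex:eccentric}
Let $G=\SL_3(\C)$ and $\lambda=k\omega_1+\omega_2$, so $n=(k+1)(k+3)$. Let $U$ be the Cartan product of $V(k\omega_1)$ with the highest weight line of $V(\omega_2)$. This subspace is Borel stable, of dimension $u=(k+1)(k+2)/2\le n/2$, and its weights add up to $u\omega_2$. Its energy is therefore $O(u)$, although $\amax=k$. So some loss for eccentric weights is unavoidable in Theorem \ref{thm:iso}.
\end{example}

\section{The Isoperimetric Inequality}\label{sec:iso}

In this section all constants depend only on $G$. Write $P=P_U$ and $\En=\En(U)$. Let $v\in V$ be a highest weight vector of norm one. For $k\in K$, put $v_k=kv$ and let $\Pi_k$ be the projection onto $\C v_k$. By \eqref{eq:schur},
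\begin{equation}\label{eq:resolution}
  n\int_K\Pi_k\,dk=I .
\end{equation}
We study the Berezin symbol \cite{Ber75} of $P$,
\[
  \sigma(k)=\langle Pv_k,v_k\rangle=\|Pv_k\|^2 .
\]
It takes values in $[0,1]$ and has mean $\delta$. We will show that small energy forces $\sigma$ to be nearly $\{0,1\}$-valued and also nearly constant. These two properties are incompatible when $\delta\le1/2$.

\subsection{The symbol is almost an indicator function}

\begin{lemma}\label{lem:gap}
Every weight $\mu\ne\lambda$ of $V$ satisfies $|\lambda+\varrho|^2-|\mu+\varrho|^2\ge c\,\amin$.
\end{lemma}

\begin{proof}
If $\beta$ is a sum of positive roots, then $(\lambda,\beta)$ is either zero or at least $c\,\amin$. Let $\mu^+$ be the dominant Weyl conjugate of $\mu$.

Suppose first that $\mu^+\ne\lambda$, and put $\beta=\lambda-\mu^+$. This is a nonzero sum of positive roots. Since $|\mu+\varrho|\le|\mu^++\varrho|$, we have
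\[
  |\lambda+\varrho|^2-|\mu+\varrho|^2\ge(\beta,\lambda+\mu^++2\varrho)\ge(\beta,\lambda).
\]
Moreover $(\beta,\lambda)=|\beta|^2+(\beta,\mu^+)>0$, so $(\beta,\lambda)\ge c\,\amin$.

Otherwise $\mu=w\lambda$ for some $w$ in the Weyl group. The quantity in question is then $2(\lambda-\mu,\varrho)$, which is positive. It also equals $2(\lambda,\varrho-w^{-1}\varrho)$, and $\varrho-w^{-1}\varrho$ is a sum of positive roots.
\end{proof}

\begin{proposition}\label{prop:indicator}
We have $\displaystyle n\int_K\sigma^2\ge u-C\,\En/\amin$.
\end{proposition}

\begin{proof}
Give $\g$ the Hermitian inner product for which $X_1,\dots,X_D$ is orthonormal, and let $E_\alpha$ be a unit root vector for each positive root $\alpha$. The usual formula for the Casimir operator shows that $2\sum_{\alpha>0}E_\alpha^*E_\alpha$ acts on the weight space $V_\mu$ by the scalar $|\lambda+\varrho|^2-|\mu+\varrho|^2$. By Lemma \ref{lem:gap}, every $w\in V$ satisfies
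\[
  \sum_{\alpha>0}\|E_\alpha w\|^2\ge c\,\amin\big(\|w\|^2-|\langle w,v\rangle|^2\big).
\]
Take $w=k^{-1}Pv_k$, so that $\|w\|^2=\langle w,v\rangle=\sigma(k)$. Since $E_\alpha v=0$, we have $E_\alpha w=k^{-1}[\Ad(k)E_\alpha,P]v_k$. The vectors $\Ad(k)E_\alpha$ are orthonormal, so
\[
  c\,\amin\big(\sigma(k)-\sigma(k)^2\big)\le\sum_{\alpha>0}\big\|[\Ad(k)E_\alpha,P]v_k\big\|^2\le\sum_i\big\|[X_i,P]v_k\big\|^2 .
\]
Multiply by $n$ and integrate over $K$. By \eqref{eq:resolution}, the right side becomes $\En$.
\end{proof}

\subsection{The symbol is almost constant}

Put $\lambda_0=\sum_{a_i>0}\omega_i$ and $\Orb=\Ad(K)\lambda_0\subseteq\p$. Only finitely many orbits $\Orb$ occur as $\lambda$ varies. The stabilizer of $\lambda_0$ in $K$ preserves the line $\C v$, so $\sigma$ is a smooth function on $\Orb$. We regard functions on $\Orb$ as functions on $K$, and we measure Lipschitz constants with the Euclidean distance of $\p$. Each $Z_i=\sqrt{-1}\,X_i\in\mathfrak k$ defines a measure preserving vector field on $\Orb$.

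For a continuous real function $\phi$ on $\Orb$, consider the Toeplitz operator
\[
  T_\phi=n\int_K\phi(k)\,\Pi_k\,dk .
\]

\begin{lemma}\label{lem:toeplitz}
If $\phi$ is $1$-Lipschitz, then $\|[T_\phi,P]\|_2^2\le C(\En+\amax u)/\amin^2$.
\end{lemma}

\begin{proof}
By \eqref{eq:resolution}, the map $J\colon V\to L^2(K)$ given by $(Jw)(k)=\sqrt n\,\langle w,v_k\rangle$ is an isometry. Moreover $[T_\phi,P]=J^*MJ$, where $M$ is the integral operator with kernel $n(\phi(k)-\phi(h))\langle Pv_h,v_k\rangle$. Hence
\begin{equation}\label{eq:kernel}
  \|[T_\phi,P]\|_2^2\le n^2\iint|\phi(k)-\phi(h)|^2\,|\langle Pv_h,v_k\rangle|^2\,dh\,dk .
\end{equation}

Write $\lambda_k=\Ad(k)\lambda$. The projection of an adjoint orbit to $\mathfrak a$ lies in the convex hull of the corresponding Weyl orbit \cite{Kos73}. Thus $(\omega_i,\Ad(k)\omega_j)\le(\omega_i,\omega_j)$ for all $i$ and $j$, and
\[
  |\lambda_k-\lambda|^2=2\sum_{i,j}a_ia_j\big((\omega_i,\omega_j)-(\omega_i,\Ad(k)\omega_j)\big)\ge\amin^2\,|\Ad(k)\lambda_0-\lambda_0|^2 .
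\]
It follows that
\begin{equation}\label{eq:lip}
  |\phi(k)-\phi(h)|\le|\lambda_k-\lambda_h|/\amin .
\end{equation}

Next, $\langle X_iv_k,v_k\rangle=(\lambda_k,X_i)$. Put $w_{i,k}=X_iv_k-(\lambda_k,X_i)v_k$. Then
\[
  \sum_i\|w_{i,k}\|^2=(\lambda,\lambda+2\varrho)-|\lambda|^2=2(\lambda,\varrho).
\]
The operator $N_k=\sum_i\langle\,\cdot\,,w_{i,k}\rangle w_{i,k}$ does not depend on the choice of the orthonormal basis of $\p$, so $N_k=kN_1k^{-1}$. By \eqref{eq:schur},
\begin{equation}\label{eq:fluct}
  n\int_K\sum_i\|Pw_{i,k}\|^2\,dk=2(\lambda,\varrho)\,u .
\end{equation}
As $X_i$ is self-adjoint, we have the identity
\[
  (\lambda_k-\lambda_h,X_i)\langle Pv_h,v_k\rangle=\langle[X_i,P]v_h,v_k\rangle-\langle Pv_h,w_{i,k}\rangle+\langle Pw_{i,h},v_k\rangle .
\]
Square it, sum over $i$ and integrate. By \eqref{eq:resolution} and \eqref{eq:fluct},
\[
  n^2\iint|\lambda_k-\lambda_h|^2\,|\langle Pv_h,v_k\rangle|^2\,dh\,dk\le3\big(\En+4(\lambda,\varrho)u\big).
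\]
Together with \eqref{eq:kernel} and \eqref{eq:lip}, this proves the lemma.
\end{proof}

The next step is the only one in this subsection that uses $P^2=P$ in an essential way. It has the same form as the estimates for Chern numbers of projections in the quantum Hall effect \cite{BES94}.

\begin{lemma}\label{lem:current}
If $\phi$ is $1$-Lipschitz, then for every $i$,
\[
  n\,\Big|\int_\Orb\phi\,Z_i\sigma\Big|\le\frac{C}{\amin}\sqrt{\En\,(\En+\amax u)} .
\]
\end{lemma}

\begin{proof}
For any operators $A$ and $B$, the terms $\tr(PAPBP)$ and $\tr(PBPAP)$ are equal. Therefore
\[
  \tr\big(P[A,B]\big)=\tr\big(PA(I-P)BP\big)-\tr\big(PB(I-P)AP\big).
\]
Since $\|[A,P]\|_2^2=\|PA(I-P)\|_2^2+\|(I-P)AP\|_2^2$, the Cauchy--Schwarz inequality gives
\[
  \big|\tr\big(P[A,B]\big)\big|\le\|[A,P]\|_2\,\|[B,P]\|_2 .
\]
On the other hand,
\[
  \tr\big(Pe^{tZ_i}T_\phi e^{-tZ_i}\big)=n\int_K\phi(k)\,\sigma(e^{tZ_i}k)\,dk .
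\]
Differentiating at $t=0$ yields $\tr(P[Z_i,T_\phi])=n\int\phi\,Z_i\sigma$. Now take $A=Z_i$ and $B=T_\phi$, and apply Lemma \ref{lem:toeplitz}.
\end{proof}

So the gradient of $\sigma$ is small when tested against Lipschitz functions. For a bounded function, this forces it to be almost constant. The following statement is a relative of Allard's constancy lemma \cite{All86}, and we prove it by the Lipschitz truncation of Acerbi and Fusco \cite{AF88}.

\begin{lemma}\label{lem:constancy}
Let $\tau$ be a smooth real function on $\Orb$ with mean zero and $|\tau|\le1$. Then
\[
  \int_\Orb\tau^2\le C\,\max_i\,\sup_\phi\Big|\int_\Orb\phi\,Z_i\tau\Big|,
\]
where $\phi$ ranges over the $1$-Lipschitz functions.
\end{lemma}

\begin{proof}
The operator $\Delta=\sum_iZ_i^2$ is the Laplacian of a $K$-invariant Riemannian metric on $\Orb$, for which $|\nabla f|^2=\sum_j(Z_jf)^2$. The Riemannian distance is comparable to the Euclidean one. Solve $\Delta w=\tau$, and put $\phi_i=Z_iw$ and $Q=\int\tau^2$. Then $\sum_iZ_i\phi_i=\tau$. Since $\Delta$ commutes with each $Z_i$, integration by parts gives $\sum_i\int|\nabla\phi_i|^2=Q$.

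Let $\mathcal M$ be the Hardy--Littlewood maximal operator on $\Orb$. It is bounded on $L^2$. Moreover, every smooth $f$ satisfies
\[
  |f(p)-f(q)|\le C\,|p-q|\,\big(\mathcal M|\nabla f|(p)+\mathcal M|\nabla f|(q)\big);
\]
see \cite[Theorem 3.2]{HK00}. Fix $L>0$ and let $Y_i=\{\mathcal M|\nabla\phi_i|>L\}$. The measure of this set satisfies $|Y_i|\le CQ/L^2$, and $\phi_i$ is $CL$-Lipschitz on its complement. Extend $\phi_i$ from that complement to a $CL$-Lipschitz function $\psi_i$ on $\Orb$. The gradient of $\phi_i-\psi_i$ vanishes almost everywhere outside $Y_i$, so
\[
  \int|\nabla(\phi_i-\psi_i)|\le|Y_i|^{1/2}Q^{1/2}+CL|Y_i|\le CQ/L .
\]
Using $|\tau|\le1$, we obtain
\[
  Q=\sum_i\int\tau\,Z_i\phi_i\le\sum_i\Big|\int\psi_i\,Z_i\tau\Big|+CQ/L .
\]
Choose the constant $L$ so that the last term is at most $Q/2$.
\end{proof}

\subsection{Completing the proof}

\begin{proof}[Proof of Theorem \ref{thm:iso}]
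Write $\En=t\,u\,\amin^2/\amax$. We may assume $t\le1$, and then $\En\le\amax u$ and $\En/\amin\le tu$. Proposition \ref{prop:indicator} gives
\[
  n\int\sigma^2\ge(1-Ct)\,u .
\]
Lemma \ref{lem:constancy} for $\tau=\sigma-\delta$, combined with Lemma \ref{lem:current}, gives
\[
  n\int\sigma^2=\delta u+n\int(\sigma-\delta)^2\le\delta u+\frac{C}{\amin}\sqrt{\En\,\amax u}=(\delta+C\sqrt t)\,u .
\]
As $\delta\le1/2$, we conclude that $C(t+\sqrt t)\ge1/2$. Hence $t\ge c$.
\end{proof}

\section{Unbounded Subgroups}\label{sec:unbounded}

Let $\Gamma=\langle S\rangle$ be Zariski dense and \emph{unbounded}, meaning that its closure in $G$ is not compact. From now on, constants may depend on $S$. Our aim is the following upper bound for the energy.

\begin{proposition}\label{prop:energy}
For every $\lambda$ and every $U\le V(\lambda)$, there is $x\in G$ with
\[
  \En(xU)\le C\amax\,\partial_SU .
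\]
\end{proposition}

The idea is that the logarithm of the volume of $xU$ is a plurisubharmonic function of $x$, and its Laplacian measures the energy. This function is almost periodic with respect to $\Gamma$ when $\partial_SU$ is small. The argument is a quantitative counterpart of the theorem of Berteloot and Oeljeklaus \cite{BO88} on plurisubharmonic functions that are invariant under a Zariski dense subgroup.

\subsection{A single element}

\begin{lemma}\label{lem:lox}
The group $\Gamma$ contains a semisimple element that lies in no compact subgroup of $G$.
\end{lemma}

\begin{proof}
Suppose not. The group $\Ad\Gamma$ acts irreducibly on $\g$. By Burnside's theorem, there are $f_j\in\Gamma$ such that the maps $\Ad f_j$ form a basis of $\End\g$. Let $O$ be the nonempty Zariski open set of those $g\in G$ for which every $gf_j$ is regular semisimple. For $g\in\Gamma\cap O$ we have $|\tr\Ad(gf_j)|\le D$ for all $j$. Since $\Ad$ is a proper map, $\Gamma\cap O$ is bounded.

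Every coset $g\Gamma$ meets $O$, so the Zariski open sets $O\gamma$ with $\gamma\in\Gamma$ cover $G$. Finitely many of them suffice. Thus $\Gamma$ is a finite union of translates of $\Gamma\cap O$ and is bounded, a contradiction.
\end{proof}

Let $\gamma$ be such an element. It lies in a maximal torus of $G$, whose maximal compact subgroup we denote by $\Theta$. We can write
\[
  \gamma=\theta_0e^H,\qquad\theta_0\in\Theta,\quad 0\ne H\in\sqrt{-1}\,\operatorname{Lie}\Theta .
\]
For $x\in G$, put
\[
  e_H(x)=\big\|(I-P_{xU})\,(\Ad(x)H)\,P_{xU}\big\|_2^2 .
\]
Fix a compact neighbourhood $B$ of the identity in $G$ and a Haar measure on $G$. This measure is invariant on both sides.

\begin{lemma}\label{lem:period}
We have $\displaystyle\int_Be_H(x)\,dx\le C\amax\,\ell_U(\gamma)$, where $C$ depends only on $\gamma$, $\Theta$ and $B$.
\end{lemma}

\begin{proof}
Let $\omega\in\Lambda^uV$ represent $U$. Fix $g\in G$ and put $Y=\Ad(g)H$. For $\theta\in\Theta$, consider the function
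\[
  \varphi_\theta(z)=\log\|g\theta e^{zH}\omega\|^2=\log\|e^{zY}g\theta\omega\|^2\qquad(z\in\C).
\]
At $x=g\theta e^{zH}$ we have $\Ad(x)H=Y$. So \eqref{eq:variance} gives
\[
  \partial_z\varphi_\theta=\tr(P_{xU}Y),\qquad\partial_z\partial_{\bar z}\varphi_\theta=e_H(x).
\]
Let $\Phi=\int_\Theta\varphi_\theta\,d\theta$. Since $e^{zH}\in\Theta$ for purely imaginary $z$, the function $\Phi$ depends only on $t=\real z$. Hence
\[
  \Phi'(t)=2\real\int_\Theta\tr\big(P_{g\theta e^{tH}U}Y\big)\,d\theta,\qquad
  \Phi''(t)=4\int_\Theta e_H(g\theta e^{tH})\,d\theta .
\]
In the formula for $\Phi'(1)$, substitute $\theta\theta_0$ for $\theta$. By Lemma \ref{lem:proj},
\[
  \Phi'(1)-\Phi'(0)=2\real\int_\Theta\tr\big((P_{g\theta\gamma U}-P_{g\theta U})Y\big)\,d\theta\le4\,\ell_U(\gamma)\,\|Y\|_\infty .
\]
We have thus shown that
\[
  \int_0^1\!\int_\Theta e_H(g\theta e^{tH})\,d\theta\,dt\le\ell_U(\gamma)\,\|\Ad(g)H\|_\infty .
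\]

Let $Q=\{\theta e^{tH}\mid\theta\in\Theta,\ 0\le t\le1\}$, and integrate this inequality over $g$ in the compact set $BQ^{-1}$. For each $q\in Q$, the set $BQ^{-1}q$ contains $B$. Since $e_H\ge0$, the left side is at least $\int_Be_H$. By \eqref{eq:opnorm}, the right side is at most $C\amax\ell_U(\gamma)$.
\end{proof}

\subsection{All directions}

\begin{proof}[Proof of Proposition \ref{prop:energy}]
Since $\Ad\Gamma$ acts irreducibly, there are $\eta_1,\dots,\eta_D\in\Gamma$ such that the vectors $H_j=\Ad(\eta_j)H$ form a basis of $\g$. For $x\in B$, each $X_i$ is a linear combination of the vectors $\Ad(x)H_j$ with uniformly bounded coefficients. Therefore
\[
  \En(xU)=2\sum_i\|(I-P_{xU})X_iP_{xU}\|_2^2\le C\sum_je_{H_j}(x).
\]
Apply Lemma \ref{lem:period} to each of the elements $\eta_j\gamma\eta_j^{-1}\in\Gamma$. With \eqref{eq:word}, this gives
\[
  \int_B\En(xU)\,dx\le C\amax\sum_j\ell_U(\eta_j\gamma\eta_j^{-1})\le C\amax\,\partial_SU .
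\]
Take a point $x\in B$ at which the integrand is at most its average.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $\langle S\rangle$ is not discrete, the claim follows from Theorem \ref{thm:nondiscrete}, which is proved in the next section. If it is discrete, then it is unbounded, because it is infinite. Let $x$ be given by Proposition \ref{prop:energy}, and apply Theorem \ref{thm:iso} to $xU$. We get
\[
  c\,\frac{\amin^2}{\amax}\,u\le\En(xU)\le C\amax\,\partial_SU .
\]
Hence $\partial_SU\ge c\,\kappa(\lambda)^{-2}u$.
\end{proof}

\section{Nondiscrete Subgroups}\label{sec:nondiscrete}

Here we prove Theorem \ref{thm:nondiscrete}. We use the following result.

\begin{theorem}[Local spectral gap, Theorem A in \cite{BIS17}]\label{thm:lsg}
Let $L$ be a connected simple Lie group and $\Lambda\le L$ a countable dense subgroup. Suppose that the Lie algebra of $L$ has a basis in which all matrices in $\Ad\Lambda$ have algebraic entries. Let $B\subseteq L$ be compact with nonempty interior. Then there are a finite set $F\subseteq\Lambda$ and a constant $C$ such that
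\[
  \int_B|f(x)|^2\,dx\le C\sum_{g\in F}\int_B|f(g^{-1}x)-f(x)|^2\,dx
\]
for every $f\in L^2(L)$ with $\int_Bf=0$.
\end{theorem}

We would like to apply this to $x\mapsto P_{x^{-1}U}$. When $L$ is not compact, that function can be almost constant on $B$, and then the inequality says nothing. We first correct this by a change of coordinates in $V$.

\subsection{Balancing the translates}

The following lemma is of Kempf--Ness type \cite{KN79}; compare \cite{KLM09}. The stability condition behind it is the intersection bound for generic translates in \cite{JS26}.

\begin{lemma}\label{lem:balance}
Let $\nu$ be a probability measure on $G$ that gives mass zero to every proper algebraic subvariety. For every $U\le V$ and every $\eta>0$, there is $b\in\GL(V)$ with
\[
  \Big\|\int P_{bxU}\,d\nu(x)-\delta I\Big\|_1\le\eta .
\]
\end{lemma}

\begin{proof}
Let $W\le V$ be a subspace of dimension $u$, represented by a unit vector $\omega_W\in\Lambda^uV$. For a positive definite operator $A$, put $\psi_W(A)=\log\langle(\Lambda^uA)\omega_W,\omega_W\rangle$. Its absolute value is at most $u\|\log A\|_\infty$. Define the continuous function
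\[
  \Psi(A)=\int\psi_{xU}(A)\,d\nu(x)-\delta\log\det A+\eta\,\|\log A\|_\infty .
\]

We claim that $\Psi$ attains its minimum. Let $Y\ne0$ be self-adjoint, with eigenvalues $y_1,\dots,y_n$. Write $p_J(W)$ for the coordinates of $\omega_W$ with respect to an orthonormal eigenbasis, and put $y_J=\sum_{j\in J}y_j$. Then
\[
  \psi_W(e^{tY})=\log\sum_J|p_J(W)|^2e^{ty_J}.
\]
This is convex in $t$ and vanishes at $t=0$. Its slope as $t\to\infty$ is
\[
  m(W)=\max\{y_J\mid p_J(W)\ne0\}\ge\sum_J|p_J(W)|^2y_J=\tr(P_WY).
\]
For each $J$, the set of $x$ with $p_J(xU)=0$ is either all of $G$ or $\nu$-null. So for almost every $x$, using \eqref{eq:schur},
\[
  m(xU)=\max_{g\in G}m(gU)\ge\int_K\tr(P_{kU}Y)\,dk=\delta\tr Y .
\]
Hence $t\mapsto\Psi(e^{tY})$ is convex, vanishes at $0$, and has slope at least $\eta\|Y\|_\infty>0$ at infinity. The set $\{Y\mid\Psi(e^Y)\le0\}$ is therefore closed and star-shaped about $0$, and it contains no ray from $0$. Such a set is compact, and the claim follows.

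Let the minimum be attained at $A=b^2$, with $b$ positive definite. Take a self-adjoint $Z$ with $\|Z\|_\infty\le1$ and put $A_t=be^{tZ}b$. We have $\|\log A_t\|_\infty\le\|\log A\|_\infty+|t|$. The derivative of $\psi_W(A_t)$ at $t=0$ is $\tr(P_{bW}Z)$, and that of $\log\det A_t$ is $\tr Z$. Minimality now gives
\[
  \tr\Big(\Big(\int P_{bxU}\,d\nu(x)-\delta I\Big)Z\Big)\ge-\eta .
\]
As $Z$ was arbitrary, this is the required bound.
\end{proof}

\subsection{Algebraic entries}

Let $\Gamma\le G$ be Zariski dense and not discrete. Let $L$ be the identity component of its closure in the usual topology, and let $\h\ne0$ be the real Lie algebra of $L$. The group $\Lambda=\Gamma\cap L$ is dense in $L$. The complex subspaces $\h+\sqrt{-1}\,\h$ and $\h\cap\sqrt{-1}\,\h$ are invariant under $\Ad\Gamma$, so they are ideals of $\g$. Thus $\h$ is either $\g$ or a real form of $\g$. In both cases $L$ is a connected simple Lie group that is Zariski dense in $G$.

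The group $G$ and all its irreducible representations are defined over $\Qbar$. We fix such a structure.

\begin{lemma}\label{lem:basis}
If $\Gamma\le G(\Qbar)$, then $\h$ has a basis in which all matrices in $\Ad\Lambda$ have algebraic entries.
\end{lemma}

\begin{proof}
Let $\mathcal B$ be a basis of $\g$ defined over $\Qbar$. If $\h=\g$, take $\mathcal B\cup\sqrt{-1}\,\mathcal B$.

Otherwise, let $\tau$ be the conjugation of $\g$ with respect to $\h$. By Schur's lemma, the antilinear maps commuting with $\Ad\Lambda$ form a complex line. Their matrices in the basis $\mathcal B$ are the solutions of linear equations over $\Qbar$. Hence $\tau=\zeta\tau_0$, where $\zeta\in\C$ and $\tau_0$ has an algebraic matrix. The identity $\tau^2=I$ shows that $|\zeta|$ is algebraic, so after rescaling $\tau_0$ we may assume that $|\zeta|=1$ and $\tau_0^2=I$.

The fixed space of $\tau_0$ is spanned by the vectors $y+\tau_0y$ with $y\in\mathcal B\cup\sqrt{-1}\,\mathcal B$. Select a basis among them. In this basis, the matrices in $\Ad\Lambda$ are real and algebraic. Multiplying it by a square root of $\zeta$ gives a basis of $\h$ and does not change these matrices.
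\end{proof}

\begin{proposition}\label{prop:algebraic}
Theorem \ref{thm:nondiscrete} holds when $S\subseteq G(\Qbar)$.
\end{proposition}

\begin{proof}
Take $\Gamma=\langle S\rangle$ and a compact neighbourhood $B$ of the identity in $L$. Normalize the Haar measure of $L$ so that $B$ has measure $1$. By Lemma \ref{lem:basis}, Theorem \ref{thm:lsg} applies. It gives a finite set $F\subseteq\Lambda$, which does not depend on $V$.

Let $U\le V$ with $\delta\le1/2$. Let $\nu$ be the distribution of $x^{-1}$ for a uniformly random $x\in B$. A nonzero regular function on $G$ restricts to a nonzero real analytic function on the connected manifold $L$, so $\nu$ vanishes on proper subvarieties. Choose $b$ as in Lemma \ref{lem:balance}, and put
\[
  R(x)=P_{bx^{-1}U},\qquad\bar R=\int_BR(x)\,dx .
\]
We have $\|\delta I\|_2^2=\delta u\le u/2$. If $\eta$ is small enough, then $\|\bar R\|_2^2\le2u/3$, and hence
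\[
  \int_B\|R(x)-\bar R\|_2^2\,dx=u-\|\bar R\|_2^2\ge u/3 .
\]
On the other hand, $R(g^{-1}x)=P_{bx^{-1}gU}$. So Lemma \ref{lem:proj} gives
\[
  \|R(g^{-1}x)-R(x)\|_2^2\le2\ell_U(g)
\]
for all $x$. Apply Theorem \ref{thm:lsg} to each matrix entry of $R-\bar R$, cut off outside the compact set $B\cup F^{-1}B$, and add the results. With \eqref{eq:word}, we obtain
\[
  u/3\le C\sum_{g\in F}\ell_U(g)\le C\,\partial_SU .\qedhere
\]
\end{proof}

\subsection{Arbitrary entries}

Unlike the spectral gap, dimension expansion is an algebraic property. This lets us remove the assumption on the entries. We now regard $S$ as a point $\mathbf s=(s_1,\dots,s_m)$ of $G^m$.

\begin{lemma}\label{lem:open}
The tuples that generate a Zariski dense nondiscrete subgroup form an open subset of $G^m$ in the usual topology.
\end{lemma}

\begin{proof}
By the theorem of Zassenhaus \cite[Theorem 8.16]{Rag72}, the identity of $G$ has an open neighbourhood $\Omega$ with the following property: the intersection of $\Omega$ with any discrete subgroup lies in a connected nilpotent Lie subgroup.

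Suppose that $\mathbf s$ generates a Zariski dense nondiscrete subgroup $\Gamma$, and let $L$ be as above. The set $\Gamma\cap\Omega\cap L$ generates a dense subgroup of $L$, so it acts irreducibly on $\g$. By Burnside's theorem, there are finitely many words $w_j$ such that $w_j(\mathbf s)\in\Omega$ and the maps $\Ad w_j(\mathbf s)$ generate the algebra $\End\g$. Both conditions persist for every tuple $\mathbf s'$ near $\mathbf s$.

By Lie's theorem, a connected nilpotent group has a common eigenvector in $\g$. So $\langle\mathbf s'\rangle$ is not discrete. In particular it is infinite, and the Lie algebra of its Zariski closure is a nonzero invariant subspace of $\g$. This subspace must be $\g$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nondiscrete}]
Let $Z\subseteq G^m$ be the smallest closed subvariety defined over $\Qbar$ that contains $\mathbf s$. By minimality, $\mathbf s$ is a smooth point of $Z$. By the implicit function theorem, it is a limit of points of $Z(\Qbar)$. Lemma \ref{lem:open} then provides a tuple $\mathbf s'\in Z(\Qbar)$ that generates a Zariski dense nondiscrete subgroup. Let $\epsilon$ be the constant that Proposition \ref{prop:algebraic} gives for $\mathbf s'$.

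Now take $U\le V$ with $u\le n/2$, and put $r=\partial_SU$. Consider the set of tuples $\mathbf t\in G^m$ for which some $u$-dimensional subspace $W\le V$ has $\partial_{\mathbf t}W\le r$. This is the projection of a closed subvariety of the product of $G^m$ with a Grassmannian. It is therefore closed, and it is defined over $\Qbar$. It contains $\mathbf s$, so it contains $Z$, and in particular $\mathbf s'$. Hence $r\ge\epsilon u$.
\end{proof}

\begin{remark}
Dimension expansion is preserved by field automorphisms of $\C$. So the conclusion of Theorem \ref{thm:nondiscrete} also holds for a discrete Zariski dense subgroup that has a nondiscrete Galois conjugate.
\end{remark}

\section{Applications and Questions}\label{sec:applications}

\subsection{A characterization of Zariski density}

\begin{corollary}\label{cor:converse}
Let $S\subseteq G$ be finite, and let $\tilde\alpha$ be the highest root. Then $\langle S\rangle$ is Zariski dense if and only if there is $\epsilon>0$ such that $V(k\tilde\alpha)$ is an $\epsilon$-dimension expander with respect to $S$ for every $k\ge1$.
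\end{corollary}

\begin{proof}
One direction is Theorem \ref{thm:main}. For the other, suppose that the Zariski closure $M$ of $\langle S\rangle$ is a proper subgroup. If $M$ is infinite, then its Lie algebra and the orthogonal complement of that algebra for the Killing form are nonzero invariant subspaces of $\g=V(\tilde\alpha)$. One of them has at most half the dimension. If $M$ is finite, then every $V(k\tilde\alpha)$ has a nonzero invariant subspace of dimension at most $|M|$, and we take $k$ large.
\end{proof}

\subsection{Covering by short words}

Let $S^{(r)}$ be the set of elements of word length at most $r$ with respect to $S\cup S^{-1}$. Write $S^{(r)}U$ for the sum of the corresponding translates of $U$.

\begin{corollary}\label{cor:cover}
Let $\langle S\rangle$ be Zariski dense. There is $C$ with the following property. If $0<\alpha,\beta\le1/2$ and $U\le V(\lambda)$ has $\dim U\ge\alpha n$, then
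\[
  \dim S^{(r)}U\ge(1-\beta)n\qquad\text{for all }r\ge C\kappa(\lambda)^2\log\frac1{\alpha\beta}.
\]
If $\langle S\rangle$ is not discrete, the factor $\kappa(\lambda)^2$ can be omitted.
\end{corollary}

\begin{proof}
The dual of $V$ has the same eccentricity as $V$. So both are $\epsilon$-dimension expanders, with $\epsilon\le1$ given by Theorem \ref{thm:main} or Theorem \ref{thm:nondiscrete}. Put
\[
  r_1=\big\lceil\log_{1+\epsilon}(1/\alpha)\big\rceil,\qquad r_2=\big\lceil\log_{1+\epsilon}(1/\beta)\big\rceil .
\]
Repeated expansion gives $\dim S^{(r_1)}U>n/2$. Let $N\le V^*$ be the annihilator of $S^{(r_1+r_2)}U$. If $\dim N\ge\beta n$, then in the same way $\dim S^{(r_2)}N>n/2$. This is impossible, since $S^{(r_2)}N$ annihilates $S^{(r_1)}U$.
\end{proof}

Both logarithms are necessary, because $S^{(r)}$ has only exponentially many elements. For $\alpha$, this is a dimension count. For $\beta$, take a subspace $W$ of codimension slightly more than $\beta n$, and let $U$ be the intersection of its translates by $S^{(r)}$. Then $S^{(r)}U\le W$, while the codimension of $U$ is at most $|S^{(r)}|$ times that of $W$.

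\subsection{Questions}

The one case in which we do not get a constant for all irreducible representations at once is the following.

\begin{question}\label{q:ecc}
Let $\langle S\rangle$ be a discrete Zariski dense subgroup of a simple group of rank at least two, for example $\SL_3(\ZZ)$. Can the factor $\kappa(\lambda)^{-2}$ be removed from Theorem \ref{thm:main}?
\end{question}

Example \ref{ex:eccentric} shows that a lower bound for the energy cannot settle this by itself. It does not give a subspace that fails to expand.

Our constants also depend on the generating set. The product theorem suggests that they should not.

\begin{question}
Is there an absolute constant $\epsilon>0$ such that every irreducible representation of $\SL_2(\C)$ is an $\epsilon$-dimension expander with respect to every finite set that generates a Zariski dense subgroup?
\end{question}

\end{document}
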